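# Flag varieties and the failure of the polarizable Jordan–Hölder property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haiden and Wu showed that some smooth projective variety violates the Jordan–Hölder property for polarizable semiorthogonal decompositions. We show that the property fails for every complete flag variety $\mathrm{Fl}_n$ with $n\ge21$. Each of these varieties has infinitely many maximal polarizable decompositions with pairwise different lists of factors. Every integer between $(\frac12+o(1))\,n!$ and $n!$ occurs as the length of a maximal polarizable decomposition. We also determine exactly which categories occur as semiorthogonal factors of complete flag varieties. Phantoms are among them.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic zero, and let $\mathrm{Fl}_n$ be the variety of complete flags in $k^n$.

A semiorthogonal decomposition (SOD) into nonzero factors is *maximal* if no factor has a nontrivial SOD. It is *polarizable* if every factor admits a Bridgeland stability condition. The *polarizable Jordan–Hölder property* says that any two maximal polarizable SODs have the same factors, up to order and equivalence.

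### Previous results

The unrestricted Jordan–Hölder property fails for Bondal's quiver and a blow-up of $\mathbb P^3$ [Ku], for the Godeaux surface [BBS], and for a rational surface [Kr]. Halpern-Leistner [HL] suggested restricting to polarizable SODs.

Haiden and Wu [HW] disproved the polarizable version. A graded Bondal quiver has maximal polarizable SODs of lengths 3 and 2, and there are variants for Fukaya categories of higher genus. Using Orlov's realization theorem, they deduced that *some* smooth projective variety is a counterexample. This is the strongest result on the polarizable property that I know.

For homogeneous varieties, the known results point the other way. The Jordan–Hölder property holds for $\mathbb P^2$ [Pi]. Exceptional sequences of line bundles of maximal length on $\mathrm{Fl}(1,\ell;\ell+1)$ are full [Ya]. Phantoms, meaning nonzero admissible subcategories with $K_0=0$, exist on many rational surfaces [Kr, MXY]. To my knowledge, neither a phantom nor a failure of even the unrestricted Jordan–Hölder property was known on a rational homogeneous variety.

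### New results

The category $D^b(\mathrm{Fl}_n)$ has a full exceptional collection of length $n!$. This is a maximal polarizable SOD. No polarizable SOD is longer, because every factor has a Grothendieck group of positive rank.

**Theorem A.**

1. *There are pairwise inequivalent categories $R_1,R_2,\dots$, each with $K_0=\mathbb Z^2$, such that for all $n\ge21$ and $d\ge1$ there is a maximal polarizable SOD*
$$D^b(\mathrm{Fl}_n)=\langle R_d,E_1,\dots,E_{n!-2}\rangle$$
*with the $E_i$ exceptional.*
2. *There is a constant $0<\rho<1$ such that every integer $\ell$ with*
$$\big(\tfrac12+\rho^{\lfloor n/3\rfloor}\big)\,n!\ \le\ \ell\ <\ n!$$
*is the length of infinitely many maximal polarizable SODs of $D^b(\mathrm{Fl}_n)$ with pairwise different lists of factors.*

The categories $R_d$ are those of [HW]. What is new is that all of them occur, with exceptional complement, in one fixed homogeneous variety. This reflects a general phenomenon.

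**Theorem B.** *Let $\mathcal E$ be a proper category over $\mathbb Q$ with a full exceptional collection. For all large $n$ there is an SOD $D^b(\mathrm{Fl}_n)=\langle\mathcal E\otimes k,E_1,\dots,E_t\rangle$ with the $E_i$ exceptional.*

**Corollary.** *For all large $n$, $D^b(\mathrm{Fl}_n)$ has a non-full exceptional collection of length $n!$. Its orthogonal is a phantom.*

**Theorem C.** *A category is equivalent to an admissible subcategory of $D^b(\mathrm{Fl}_n)$ for some $n$ if and only if it has the form $\mathcal A\otimes_Kk$, where*

- *$K\subset k$ is a number field;*
- *$\mathcal A$ is smooth and proper over $K$;*
- *the class of the diagonal bimodule lies in the image of $K_0(\mathcal A^{op})\otimes K_0(\mathcal A)\to K_0(\mathcal A^{op}\otimes_K\mathcal A)$.*

The method is to embed derived categories of finite posets in those of flag varieties. I do not claim that the bound 21 is optimal. The method says nothing about projective spaces or Grassmannians.

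## 2. Conventions and two constructions

"Category" means idempotent complete pretriangulated dg category, or equivalently linear stable $\infty$-category. $\mathrm{Hom}$ denotes the complex of morphisms. Fibres, limits and functor categories are taken in the homotopical sense. In an SOD there are no morphisms from later factors to earlier ones. This section works over any field.

Call a category *exceptional* if it is proper and has a full exceptional collection. Such a category is smooth. In a smooth proper category, semiorthogonal factors are admissible and can be mutated, and every exact linear functor to $\mathrm{Perf}\,k$ is corepresentable.

Write
$$\mathcal A\preceq\mathcal D$$
if $\mathcal D$ is smooth and proper and has an SOD in which one factor is equivalent to $\mathcal A$ and each other factor is generated by an exceptional object. By mutating those objects, we may put $\mathcal A$ first. The relation $\preceq$ is transitive and is preserved by field extension.

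### One-point extensions

Let $\mathcal D$ be smooth and proper, and let $M:\mathcal D\to\mathrm{Perf}\,k$ be an exact linear functor. Define $\mathcal D[M]$ as the category of triples $(X,V,\alpha)$ with $X\in\mathcal D$, $V\in\mathrm{Perf}\,k$ and $\alpha:V\to MX$. Its morphisms are
$$\mathrm{Hom}\big((X,V,\alpha),(X',V',\alpha')\big)=\mathrm{fib}\big(\mathrm{Hom}(X,X')\oplus\mathrm{Hom}(V,V')\to\mathrm{Hom}(V,MX')\big).\tag{1}$$
Thus $\mathcal D[M]=\langle(0,k,0),\mathcal D\rangle$.

Conversely, an SOD is determined by its factors and its gluing bimodule [KL, §4]. So every proper category $\langle E,\mathcal D\rangle$ with $E$ exceptional has the form $\mathcal D[M]$. Shifting $M$ does not change $\mathcal D[M]$ up to equivalence.

**Lemma 1.**

(a) *If $i:\mathcal A\to\mathcal D$ realizes $\mathcal A\preceq\mathcal D$, then $\mathcal A[Mi]\preceq\mathcal D[M]$.*

(b) *Suppose $M=\mathrm{Hom}(s,-)$ and $N(s)=0$. Let $\mathcal B\subset\mathcal D[M\oplus N]$ consist of the triples for which $V\to NX$ is an isomorphism. Then $\mathcal B\preceq\mathcal D[M\oplus N]$.*

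*Proof.* (a) If $\mathcal D=\langle i\mathcal A,E_1,\dots,E_t\rangle$, then $\mathcal D[M]=\langle(0,k,0),i\mathcal A,E_1,\dots,E_t\rangle$. The first two factors generate $\mathcal A[Mi]$.

(b) Put $E=(s,k,(\mathrm{id}_s,0))$. By (1),
$$\mathrm{Hom}(E,(X,V,\alpha))=\mathrm{fib}(MX\oplus V\to MX\oplus NX)=\mathrm{fib}(V\to NX).$$
Hence $E$ is exceptional and $E^\perp=\mathcal B$. ∎

Part (b) abstracts the exceptional object in Bondal's example.

### Posets

For a finite poset $P$, put $D(P)=\mathrm{Fun}(P,\mathrm{Perf}\,k)$. This is the bounded derived category of the incidence algebra. The projectives $h_p$, defined by $\mathrm{Hom}(h_p,X)=X(p)$, form a full exceptional collection. We use three facts.

- **(P1)** If $P\subset P'$ has the induced order, then left Kan extension realizes $D(P)\preceq D(P')$. Indeed, its image is generated by a subcollection of the projectives.
- **(P2)** For $Z\subset P$, let $D(P,Z)$ consist of the diagrams vanishing on $Z$. Then $D(P,Z)=\langle h_z:z\in Z\rangle^\perp\preceq D(P)$.
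- **(P3)** If $u\notin Z$ is minimal in $P$, then $D(P,Z)=D(P\setminus\{u\},Z)[M]$, where $MX=\lim_{p>u}X(p)$.

The operation $\mathrm{Fun}(P,-)$ preserves SODs, and $\mathrm{Fun}(P,\mathcal A)$ has an SOD into $|P|$ copies of $\mathcal A$.

Let $I=\{0<1\}$ and
$$\mathcal C_m=D(I^m).$$
Suppose $J\subset P$ is a subset such that every $p\in P$ is the least upper bound of $\{j\in J:j\le p\}$. Sending $p$ to this set embeds $P$ in $I^{|J|}$, so
$$D(P)\preceq\mathcal C_{|J|}.\tag{2}$$
One can always take $J=P$.

## 3. Cubes inside flag varieties

The next lemma is a relative form of the known $A_2$ subcategory of $D^b(\mathrm{Fl}_3)$; compare [KS].

**Lemma 2.** *Let $\mathcal V$ be a vector bundle of rank $r\ge3$ on a smooth projective variety $S$. Let $\pi:Y\to S$ parametrize flags $V_1\subset V_2\subset\mathcal V$ of ranks 1 and 2. Then $D^b(Y)$ has an SOD consisting of $\mathrm{Fun}(I,D^b(S))$ and $r(r-1)-2$ copies of $D^b(S)$.*

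*Proof.* Put $L_1=V_1$ and $L_2=V_2/V_1$. Factor $\pi$ into projective bundles $Y\xrightarrow{q}Y_1\xrightarrow{p}S$. Orlov's projective bundle formula gives
$$D^b(Y)=\langle D^b(Y_1)\otimes L_2,\ D^b(Y_1),\ \dots\rangle,$$
with $r-1\ge2$ blocks. For every integer $a$, it also gives
$$D^b(Y_1)=\langle D^b(S)\otimes L_1^a,\dots,D^b(S)\otimes L_1^{a-r+1}\rangle.$$
Take $a=r-1$ in the first block and $a=1$ in the second. We obtain an SOD into $r(r-1)$ copies of $D^b(S)$, in which $D^b(S)\otimes L_2$ is immediately followed by $D^b(S)\otimes L_1$. Now
$$R\pi_*(L_1\otimes L_2^{-1})=Rp_*\big(L_1\otimes(\mathcal V/L_1)^\vee\big)=Rp_*\Omega^1_{Y_1/S}=\mathcal O_S[-1].$$
So $\mathrm{Hom}(\pi^*F\otimes L_2,\pi^*G\otimes L_1[1])=\mathrm{Hom}(F,G)$, naturally in $F$ and $G$. These two factors are therefore glued along the diagonal bimodule, and they generate $\mathrm{Fun}(I,D^b(S))$. ∎

**Proposition 3.** *If $n\ge2m+1$, then $\mathcal C_m\preceq D^b(\mathrm{Fl}_n)$.*

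*Proof.* Let $S_j$ parametrize flags $V_1\subset\dots\subset V_{2j}\subset k^n$. It is a tower of projective bundles, so $D^b(S_j)$ is exceptional.

For $j<m$, the bundle $k^n/V_{2j}$ has rank at least 3, so Lemma 2 applies to $S_{j+1}\to S_j$. If $\mathcal C_j\preceq D^b(S_j)$, then
$$\mathcal C_{j+1}=\mathrm{Fun}(I,\mathcal C_j)\preceq\mathrm{Fun}(I,D^b(S_j))\preceq D^b(S_{j+1}).$$
By induction, $\mathcal C_m\preceq D^b(S_m)$. Finally, $\mathrm{Fl}_n\to S_m$ is a tower of projective bundles, so $D^b(S_m)\preceq D^b(\mathrm{Fl}_n)$. ∎

## 4. Proof of Theorem A

### 4.1. The factors $R_d$

Let $\mathrm{Kr}_e$ be the graded Kronecker category. Its objects are pairs $X_0,X_1\in\mathrm{Perf}\,k$ with maps $a:X_0\to X_1$ and $b:X_0\to X_1[e]$. Put $f(X)=\mathrm{fib}(a)$ and $g(X)=\mathrm{fib}(b)$, and define
$$B_d=\mathrm{Kr}_0\big[f[d]\oplus g\big].$$

This is the perfect derived category of Bondal's quiver $1\rightrightarrows2\rightrightarrows3$. The arrows are $a_1,b_1:1\to2$ and $a_2,b_2:2\to3$, with relations $a_2b_1=b_2a_1=0$. The grading is $|b_1|=d$, with the other arrows in degree zero. Indeed, the radical of the projective at vertex 1 is the direct sum of the modules spanned by $\{b_1,b_2b_1\}$ and $\{a_1,a_2a_1\}$, and these corepresent $f[d]$ and $g$.

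We use two known results.

- **[HW, §3 and §4.2].** For $d\ne0$ there is an SOD $B_d=\langle R_d,E\rangle$ with $E$ exceptional, where $R_d$ admits a stability condition and has no nontrivial SOD. The category $R_d$ is the partially wrapped Fukaya category of a torus with one boundary component and one marked point, with the line field given by the grading.
- **[JSW].** Partially wrapped Fukaya categories of two graded marked surfaces are triangle equivalent only if an orientation-preserving homeomorphism identifies the marked surfaces and, up to homotopy, their line fields.

On the one-holed torus, the gcd of the winding numbers along two simple closed curves meeting once is an invariant of the line field [HW, §3]. The cycles $(a_1,b_1)$ and $(a_2,b_2)$ of the quiver give two such curves, with winding numbers $\pm d$ and $0$. Hence $R_1,R_2,\dots$ are pairwise inequivalent. Also $K_0(R_d)=\mathbb Z^2$, because $K_0(B_d)=\mathbb Z^3$.

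### 4.2. One cube contains all of them

**Proposition 4.** *For every $d\ge1$ we have $B_d\preceq\mathcal C_{10}$.*

*Proof.* **Step 1: a poset with 14 elements.** Let $\Pi$ have elements $x_i,x_i',y_i,y_i'$ for $i=0,1$, together with $w,w',u,v,z_u,z_v$. Its order is generated by
$$x_i,x_i'<y_i,y_i',\qquad x_1'<w,w'<y_1',\qquad u,v<x_0,x_1,$$
$$u<z_u<y_0,y_1,\qquad v<z_v<y_0',y_1'.$$
The only common upper bound of $x_i$ and $z_u$ is $y_i$. The only common upper bound of $x_i$ and $z_v$ is $y_i'$. So (2) applies with $J$ the set of ten non-maximal elements. With $Z=\{w,w',z_u,z_v\}$, we get
$$D(\Pi,Z)\preceq\mathcal C_{10}.$$

For $e=0,1$, let $H_e$ be the category of representations of the graded quiver with four arrows
$$x\to y,\quad x\to y',\quad x'\to y,\quad x'\to y'.$$
The last arrow has degree $-e$ and the others have degree zero. By (P3),
$$D(\Pi\setminus\{u,v\},Z)=H_0\times H_1.$$
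The shift in $H_1$ arises because $X(w)\times_{X(y_1')}X(w')=X(y_1')[-1]$.

Put $f_i=\mathrm{fib}(X(x_i)\to X(y_i))$ and $g_i=\mathrm{fib}(X(x_i)\to X(y_i'))$. Then
$$\lim_{p>u}X(p)=\big(X(x_0)\oplus X(x_1)\big)\times_{X(y_0)\oplus X(y_1)}X(z_u)=f_0\oplus f_1.$$
In the same way, the limit over $p>v$ is $g_0\oplus g_1$. Thus (P3) gives
$$D(\Pi,Z)=(H_0\times H_1)[f_0\oplus f_1][g_0\oplus g_1].\tag{3}$$

**Step 2: contracting arrows.** Suppose an arrow of a graded acyclic quiver is the only path between its endpoints. The cone of the corresponding map of projectives is a mutation of a projective, so it is exceptional. Its right orthogonal consists of the representations on which the arrow is invertible.

In $H_e$, contract $x'\to y$ in this way, and then contract the resulting arrow $y\to y'$. This gives $\mathrm{Kr}_e\preceq H_e$. Under this embedding, $f_e$ and $g_e$ restrict to $f$ and $g$.

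**Step 3: exceptional objects of $\mathrm{Kr}_1$.** Let $W_j\subset k[a,b]$ be the space of homogeneous polynomials of degree $j$, with $W_{-1}=0$. Place $a^ib^l$ in cohomological degree $l$. For $j\ge0$, let
$$F_j=(W_{j-1}\rightrightarrows W_j)\in\mathrm{Kr}_1,$$
where the arrows are multiplication by $a$ and $b$.

The underlying ungraded modules are the consecutive preprojective Kronecker modules. For graded modules with zero differential, the total cohomology of $\mathrm{Hom}$ is the sum of the ungraded $\mathrm{Hom}$ and $\mathrm{Ext}^1$. So $(F_j,F_{j+1})$ is an exceptional pair.

The pair is full. Indeed, $F_0$ and $F_1$ are the projectives, and for $j\ge1$ there are Koszul exact sequences
$$0\to F_{j-1}[-1]\to F_j\oplus F_j[-1]\to F_{j+1}\to0.$$
Hence $\langle F_j\rangle\preceq\mathrm{Kr}_1$. The cokernels of $a$ and $b$ on $F_j$ are spanned by $b^j$ and $a^j$, so
$$f(F_j)=k[-j-1],\qquad g(F_j)=k.$$

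**Step 4.** We now have $\mathrm{Kr}_0\times\langle F_{d-1}\rangle\preceq H_0\times H_1$. By (3) and Lemma 1(a), the category of data
$$X\in\mathrm{Kr}_0,\quad U,V,W\in\mathrm{Perf}\,k,\quad U\to f(X)\oplus W[-d],\quad V\to g(X)\oplus W$$
is $\preceq D(\Pi,Z)$.

The functors $f(X)$ and $g(X)$ are corepresented by objects with $U=V=W=0$. We can therefore apply Lemma 1(b) twice, first imposing $V\cong W$ and then $U\cong W[-d]$. What remains is the category of triples $(X,W,W\to f(X)[d]\oplus g(X))$, which is $B_d$. ∎

For $n\ge21$, Propositions 3 and 4 give
$$R_d\preceq B_d\preceq\mathcal C_{10}\preceq D^b(\mathrm{Fl}_n).$$
Comparing ranks of $K_0$ shows that there are $n!-2$ exceptional factors. By §4.1 the resulting SOD is maximal and polarizable. This proves Theorem A(1).

### 4.3. Lengths

Fix $d\ge1$. Let $\mathcal D$ be an exceptional category whose $K_0$ has rank $r$. Let $c(\mathcal D)$ be the largest $c$ such that, for *every* $0\le i\le c$, there is an SOD of $\mathcal D$ into $i$ copies of $R_d$ and $r-2i$ exceptional objects. Put
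$$\delta(\mathcal D)=r-2c(\mathcal D).$$
Then $\delta$ is subadditive on SODs into exceptional categories.

The category $\mathcal C_{m+10}=\mathrm{Fun}(I^m,\mathcal C_{10})$ decomposes in two ways.

- It has an SOD into $2^m$ copies of $\mathcal C_{10}$. Since $R_d\preceq\mathcal C_{10}$, this realizes every $0\le i\le2^m$.
- Applying $\mathrm{Fun}(I^m,-)$ to $\mathcal C_{10}=\langle R_d,E_1,\dots,E_{1022}\rangle$ gives an SOD into $2^m$ copies of $R_d$ and $1022$ copies of $\mathcal C_m$. This realizes every $i$ from $2^m$ to $2^m+1022\,c(\mathcal C_m)$.

Therefore $\delta(\mathcal C_{m+10})\le1022\,\delta(\mathcal C_m)$. With $\theta=(511/512)^{1/10}$, it follows that
$$\delta(\mathcal C_m)\le2^m(511/512)^{\lfloor m/10\rfloor}\le2(2\theta)^m.$$

Now put $m=\lfloor n/3\rfloor$. Let $S$ be the partial flag variety obtained by forgetting the $V_i$ with $i<3m$ and $3\nmid i$. By Kapranov [Ka], $D^b(S)$ is exceptional, of rank $n!/6^m$.

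The map $\mathrm{Fl}_n\to S$ is a tower of $m$ flag bundles of rank 3 vector bundles. By Lemma 2, each stage replaces a factor $\mathcal C_i$ by one copy of $\mathcal C_{i+1}$ and four copies of $\mathcal C_i$. Hence
$$\delta(D^b(\mathrm{Fl}_n))\le\frac{n!}{6^m}\sum_{i=0}^m\binom mi4^{m-i}\cdot2(2\theta)^i=2\rho^m\,n!,\qquad\rho=\frac{2+\theta}{3}<1.$$

An SOD with $i$ copies of $R_d$ and all other factors exceptional is maximal and polarizable, and has length $n!-i$. So every length from $(n!+\delta)/2$ to $n!$ occurs. For $i>0$, varying $d$ gives pairwise different lists of factors. This proves Theorem A(2). ∎

**Remark.** Let $X$ be the blow-up of $\mathbb P^2$ at a point. It has the full exceptional collection $\mathcal O,\mathcal O(E),\mathcal O(H),\mathcal O(2H)$, with $\mathrm{Hom}(\mathcal O,\mathcal O(E))=k$. Thus $\mathcal C_1\preceq D^b(X)$, and $\mathcal C_m\preceq D^b(X^m)$. The toric Fano variety $X^{10}$ therefore also contains every $R_d$ with exceptional complement.

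## 5. Proof of Theorem B

In this section we work over $\mathbb Q$. For a finite poset $P$, let $P_\bot$ be $P$ with a new least element $\bot$. Extension by zero identifies $D(P)$ with $D(P_\bot,\{\bot\})$.

A *labelled complex* is a finite simplicial complex $\Sigma$ with a vertex $o$, together with a monotone map $\lambda$ from its face poset to $P_\bot$ such that $\lambda^{-1}(\bot)=\{o\}$. The simplices with label at most $p$ form a subcomplex $\Sigma_p$ containing $o$.

**Lemma 5.** *Up to shift, every $G\in D(P)$ is isomorphic to the diagram $p\mapsto C_*(\Sigma_p,o;\mathbb Q)$ of some labelled complex.*

*Proof.* Represent $G$ by a bounded complex of finite sums of projectives. After a shift, its terms lie in homological degrees $N,\dots,2N-2$ for some $N\ge2$. Add the summands one at a time, in order of increasing degree. This gives $0=G_0,G_1,\dots,G_t=G$, where each step has the form
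$$G_{j+1}=\mathrm{Cone}\big(c:h_p[e-1]\to G_j\big),\qquad c\in H_{e-1}(G_j(p)),\quad N\le e\le2N-2.$$

We realize $G_j$ inductively, keeping every $\Sigma_q$ $(N-1)$-connected. Start with $\Sigma=\{o\}$.

For an $(N-1)$-connected space, the rational Hurewicz map is an isomorphism in positive degrees up to $2N-2$. So a nonzero multiple of $c$ is represented by a map $\gamma:S^{e-1}\to\Sigma_p$. We may take $\gamma$ simplicial for some triangulation of the sphere. Attach its simplicial mapping cone to $\Sigma$, and give all new simplices the label $p$. The labelling remains monotone.

Up to homotopy, this attaches an $e$-cell to $\Sigma_q$ for $q\ge p$ and leaves the other $\Sigma_q$ unchanged. Connectivity is preserved because $e\ge N$. The new chain diagram is the cone of a nonzero multiple of $c$, which is isomorphic to $G_{j+1}$. ∎

**Lemma 6.** *For every exact functor $M:D(P)\to\mathrm{Perf}\,\mathbb Q$, there is a finite poset $P'$ with $D(P)[M]\preceq D(P')$.*

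*Proof.* After shifting $M$, write $M=\mathrm{Hom}(G,-)$ with $G$ realized as in Lemma 5. Let $F$ be the face poset of $\Sigma$.

By barycentric subdivision, the left Kan extension $\lambda_!\mathbb Q$ of the constant diagram on $F$ is $p\mapsto C_*(\Sigma_p;\mathbb Q)$. The vertex $o$ gives an exact triangle $h_\bot\to\lambda_!\mathbb Q\to G$. If $X(\bot)=0$, it follows that
$$\mathrm{Hom}(G,X)=\mathrm{Hom}(\lambda_!\mathbb Q,X)=\lim_{\sigma\in F}X(\lambda\sigma).\tag{4}$$

Extend the orders on $P_\bot$ and $F$ to $P_\bot\sqcup F$ by declaring $p<\sigma$ when $p\le\lambda\sigma$. By (P1) and (P2), $D(P)\preceq D(P_\bot\sqcup F)$. This embedding sends $X$ to a diagram with value $X(\lambda\sigma)$ at $\sigma$.

Form $P'$ by adding one minimal element that lies below exactly the elements of $F$. Then (4), Lemma 1(a) and (P3) give
$$D(P)[M]\preceq D(P_\bot\sqcup F)[\textstyle\lim_F]=D(P').\qquad∎$$

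*Proof of Theorem B.* We show that $\mathcal E\preceq D(P)$ for some finite poset $P$, by induction on the length of the exceptional collection. For length zero there is nothing to prove.

Write $\mathcal E=\mathcal E'[M]$, and let $i$ realize $\mathcal E'\preceq D(P)$. If $i^*$ is its left adjoint, then $M=(Mi^*)i$. Lemmas 1(a) and 6 give
$$\mathcal E\preceq D(P)[Mi^*]\preceq D(P').$$
This completes the induction. Now extend scalars to $k$ and apply (2) and Proposition 3. ∎

*Proof of the Corollary.* Let $X$ be the blow-up of $\mathbb P^2_{\mathbb C}$ in ten general points. It has a full exceptional collection of length 13. Krah [Kr, Theorem 1.1] constructs a non-full exceptional collection of 13 line bundles on $X$.

His proof uses generality only to obtain the vanishing of finitely many cohomology groups of line bundles. This is a nonempty Zariski open condition on the ten points, so we may choose the points in $\mathbb P^2(\mathbb Q)$.

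The orthogonal $\mathcal P$ of his collection is then defined over $\mathbb Q$ and is nonzero over every extension field. By Theorem B,
$$\mathcal P_k\preceq D^b(X_k)\preceq D^b(\mathrm{Fl}_n)$$
for large $n$. The group $K_0(\mathcal P_k)$ is a rank zero summand of $\mathbb Z^{13}$, so it vanishes. The complementary exceptional collection therefore has length $n!$. ∎

## 6. Proof of Theorem C

Call a functor $c\mapsto\mathrm{Hom}(G,c)\otimes F$ *elementary*. For a smooth proper category, perfect bimodules are the same as exact linear endofunctors. The condition on the diagonal in Theorem C says that the class of the identity is an integer combination of classes of elementary functors.

### Necessity

By [BOR], the SODs of a smooth projective family are represented by an algebraic space étale over the base. Apply this to $\mathrm{Fl}_n$ over $\mathbb Q$. Every SOD over $k$ then descends to a number field $K\subset k$.

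The identity of an exceptional category is an iterated extension of elementary functors. Composing with the inclusion of an admissible subcategory and with its adjoint shows that the same holds for the subcategory. This proves necessity.

### Sufficiency

We need three lemmas. As I recall them, the statements of Lemmas 7 and 8 are due to Efimov, in his work on the Wall finiteness obstruction for dg categories. I include proofs.

**Lemma 7.** *A category $\mathcal A$ over $K$ as in Theorem C embeds fully faithfully in an exceptional category over $K$.*

*Proof.* The elementary functors generate a dense triangulated subcategory of the perfect bimodules. By Thomason [Th], an object belongs to a dense triangulated subcategory exactly when its class lies in the image of that subcategory's $K_0$. So the identity is obtained from $0$ by repeatedly taking cones of maps from elementary functors.

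Every functor obtained in this way factors through an exceptional category. To see this, suppose $\Phi=pi$, with $i:\mathcal A\to\mathcal E$, $p:\mathcal E\to\mathcal A$ and $\mathcal E$ exceptional. A map $\mathrm{Hom}(G,-)\otimes F\to\Phi$ gives natural maps $\alpha_c:\mathrm{Hom}(G,c)\to\mathrm{Hom}(F,pic)$. Its cone factors through $\mathcal E[\mathrm{Hom}(F,p-)]$ by
$$c\mapsto(ic,\mathrm{Hom}(G,c),\alpha_c),\qquad(e,V,\alpha)\mapsto\mathrm{Cone}(V\otimes F\to pe).$$
We may therefore write $\mathrm{id}_{\mathcal A}=pi$ with $\mathcal E$ exceptional.

Glue two copies of $\mathcal E$ along the bimodule
$$M(e,e')=\mathrm{Hom}(e,ipe')\times_{\mathrm{Hom}(pe,pe')}\mathrm{Hom}(ipe,e').$$
The resulting category of triples $(e,e',\mu\in M(e,e'))$ is exceptional. Map $c$ to $(ic,ic,(\mathrm{id},\mathrm{id}))$.

For $c,c'\in\mathcal A$, put $H=\mathrm{Hom}(ic,ic')$. The retraction $p$ splits $H=\mathrm{Hom}(c,c')\oplus H'$. Morphisms between the images of $c$ and $c'$ form the fibre of
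$$H\oplus H\to M(ic,ic')=\mathrm{Hom}(c,c')\oplus H'\oplus H',\qquad(\varphi,\psi)\mapsto(\varphi-ip\psi,\ ip\varphi-\psi).$$
This map is an isomorphism on $H'\oplus H'$, and is the difference map on the two copies of $\mathrm{Hom}(c,c')$. Its fibre is the diagonal copy of $\mathrm{Hom}(c,c')$, so the functor is fully faithful. ∎

A dg category, not assumed pretriangulated, is *finite cell* if it is built from finitely many objects by freely adjoining finitely many arrows $x$ in turn, with each $dx$ in the part already built. We write $\mathrm{Mod}$ for the unbounded derived category of modules.

**Lemma 8.** *Let $\Gamma$ be finite cell over $\mathbb Q$. There is an exceptional category $\mathcal E$ over $\mathbb Q$ such that, for every extension $K$, the $\Gamma_K$-modules with finite-dimensional total cohomology embed fully faithfully in $\mathcal E_K$.*

*Proof.* We construct an exceptional category $\mathcal E$ and a set of objects $S\subset\mathcal E$ with
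$$\mathrm{Mod}\,\Gamma=S^\perp\subset\mathrm{Ind}\,\mathcal E.$$
We also require each evaluation functor $X\mapsto X(s)$ to be the restriction of $\mathrm{Hom}(G_s,-)$ for some $G_s\in\mathcal E$. If there are no arrows, this is clear.

Now adjoin $x:s\to t$ with $dx=a$ of degree $e$. By Neeman's localization theorem [Ne], the Verdier quotient $\mathcal E/\langle S\rangle$ embeds fully faithfully in the compact objects of $S^\perp$. So $a$ is represented by a roof in $\mathcal E$. After replacing $G_s$ by an object isomorphic to it in the quotient, $a$ extends to a natural map
$$\mathrm{Hom}(G_s,-)\to\mathrm{Hom}(G_t,-)[e].$$
Let $M$ be its fibre.

A module over the enlarged dg category is a $\Gamma$-module $X$ with a null-homotopy of $a:X(s)\to X(t)[e]$. Equivalently, it is a triple $(X,V,V\to MX)$ in $\mathrm{Ind}(\mathcal E[M])$ such that $X\in S^\perp$ and $V\to X(s)$ is an isomorphism. These conditions are the vanishing of functors corepresented by objects of $\mathcal E[M]$. This completes the induction.

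The description is preserved by field extension. Let $X$ be a $\Gamma_K$-module with finite-dimensional cohomology. Every $G\in\mathcal E_K$ localizes to a perfect $\Gamma_K$-module, so $\mathrm{Hom}(G,X)$ has finite-dimensional cohomology. Since $\mathcal E_K$ is smooth, $X$ lies in $\mathcal E_K$. ∎

**Lemma 9.** *Let $\mathcal T$ be exceptional over a number field $K$. Then $\mathcal T$ embeds fully faithfully in $\mathcal E_K$ for some exceptional category $\mathcal E$ over $\mathbb Q$.*

*Proof.* Write $\mathcal T=\mathrm{Perf}\,\Lambda$ with $\Lambda$ proper and finite cell over $K$, with generators $x_j$. Such a model is obtained from the exceptional collection by adjoining generators in order of increasing distance between their endpoints.

Write $K=\mathbb Q(\xi)$, and let $\mu$ be the minimal polynomial of $\xi$. Put
$$A=\mathbb Q\langle t,y\rangle,\qquad|t|=0,\quad|y|=-1,\quad dy=\mu(t).$$
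The map $A\to H^0(A)=K$ has two properties.

(i) *It has a section in the homotopy category of dg $\mathbb Q$-algebras.* The Postnikov tower of $A$ consists of square-zero extensions. The obstructions to lifting through it lie in the groups $HH^{j+2}(K/\mathbb Q,H^{-j}A)$ for $j\ge1$. These vanish because $K/\mathbb Q$ is separable.

(ii) *Restriction along the induced $K$-linear map $A_K\to K$ is fully faithful.* Since $A_K$ is semi-free, $K\otimes^L_{A_K}K$ is the sum of $K$ and a shift of the linearized complex of generators. That complex is $K\xrightarrow{\mu'(\xi)}K$, which is acyclic.

Let $\widetilde\Lambda$ be the graded $\mathbb Q$-linear category with the same objects as $\Lambda$, freely generated by a copy of $K$ at each object and by arrows $\tilde x_j$. These arrows are not required to commute with $K$.

Let $\sum u_l\otimes v_l\in K\otimes_{\mathbb Q}K$ be the separability idempotent. The element $\sum u_l\tilde x_jv_l$ commutes with $K$. Sending $x_j$ to it therefore defines a functor $\iota:\Lambda\to\widetilde\Lambda$. Set $d\tilde x_j=\iota(dx_j)$. Since $\sum u_lv_l=1$, we have $d\iota=\iota d$, and so $d^2=0$.

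Form the homotopy pushout of $\widetilde\Lambda$ along the section $K\to A$ at each object, and call it $\Gamma$. It is obtained from copies of $A$ by attaching finitely many cells. Hence it is finite cell over $\mathbb Q$, up to quasi-equivalence.

Now extend scalars to $K$ and push out along $A_K\to K$ at each object. The composite $K\otimes_{\mathbb Q}K\to A_K\to K$ is multiplication. The result is therefore $K$-linear and freely generated by the $\tilde x_j$, and $\iota(x_j)$ becomes $\tilde x_j$. So the result is $\Lambda$.

Module categories turn homotopy pushouts into pullbacks. Thus $\mathrm{Mod}\,\Lambda\to\mathrm{Mod}\,\Gamma_K$ is a pullback of a product of the functors in (ii), and it is fully faithful. It sends $\mathcal T$ to modules with finite-dimensional cohomology. Lemma 8 finishes the proof. ∎

Let $\mathcal A$ be as in Theorem C. Lemmas 7 and 9 embed $\mathcal A\otimes_Kk$ in $\mathcal E\otimes k$, with $\mathcal E$ exceptional over $\mathbb Q$. Theorem B embeds the latter in $D^b(\mathrm{Fl}_n)$ for large $n$. The image of $\mathcal A\otimes_Kk$ is admissible because it is smooth and proper. This proves Theorem C. ∎
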